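# The exact range of replica symmetry in misspecified Bayesian linear regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** Empirical Bayes procedures evaluate a marginal likelihood at priors that did not generate the data. For linear regression with Gaussian design and proportional dimensions, the replica method predicts this marginal likelihood, and the law of a posterior sample, through a scalar Gaussian channel. For misspecified priors, the prediction has been proved under log-concavity or a log-Sobolev inequality for the posterior. We determine exactly when the predicted marginal likelihood is correct. A replica-symmetric fixed point is valid if and only if a mutual information in the scalar channel stays above an explicit curve. The Almeida–Thouless condition is the infinitesimal form of this inequality, and an example with Gaussian mixture priors shows that it is not sufficient. At nondegenerate parameters, including those of the computationally hard phase, we show that the prediction is exact for all priors near the true one. The main step is to prove that a first-order condition certifies global optimality in a Parisi-type problem to which the usual convexity argument does not apply.

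## 1 Introduction

Consider the linear model
$$\mathbf y=\mathbf X\boldsymbol\theta^*+\boldsymbol\varepsilon,\qquad \mathbf X\in\mathbb R^{n\times d},$$
where $n$ and $d$ are comparable and the coordinates of $\boldsymbol\theta^*$ have an unknown law $g_*$. An empirical Bayes analysis selects a prior $g$ by climbing the marginal likelihood of $\mathbf y$, and then reports the posterior under $g$. The priors visited along the way differ from $g_*$. A theory of such methods therefore needs the marginal likelihood and the posterior under a misspecified prior.

For i.i.d. designs, the replica method predicts both [2, 3, 4]. It reduces them to a scalar Gaussian channel whose two noise levels solve a pair of fixed-point equations. This replica-symmetric prediction is a theorem when $g=g_*$ [5, 6]. For $g\ne g_*$ it was proved in a log-concave setting in [7]. Fan, Ko, Loureiro, Lu and Shen [1] proved it when the posterior satisfies a log-Sobolev inequality (LSI), as part of their analysis of empirical Bayes Langevin dynamics.

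The simulations in [1] suggest a much wider range of validity. For Gaussian mixture priors, those authors checked numerically the Almeida–Thouless (AT) condition, which is the local stability test of the replica method. On that basis they conjectured that the replica-symmetric free energy is exact in their example, whether or not an LSI holds [1, Example 2.17]. This raises two questions.

1. *Range of validity.* For which priors, noise levels and sample sizes is the prediction exact? Is the AT condition enough?
2. *Small misspecification.* Does the formula for $g=g_*$ survive a small change of the prior when no LSI is available?

We answer both for Gaussian designs.

### 1.1 Summary of results

Let $\delta=\lim n/d$, and let $\sigma^2$ be the assumed noise variance. At a fixed point, let $Y$ be the output of the scalar channel, $\omega$ its assumed precision, and $\theta$ a posterior sample given $Y$.

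1. The fixed point gives the correct free energy, at its own level of estimation error, if and only if
$$I(\theta;\sqrt t\,\theta+Z'\mid Y)\ \ge\ \frac\delta2\log\Big(1+\frac t\omega\Big)-\frac{\sigma^2t}2\qquad\text{for all }t\ge0,$$
where $Z'$ is an independent standard Gaussian. This yields a necessary and sufficient condition for the replica-symmetric formula for the marginal likelihood (Theorem 2.4). It also identifies the limiting joint law of the truth and a posterior sample (Theorem 2.6).

2. If the well-specified potential has a unique nondegenerate minimizer, these predictions are exact for all priors near $g_*$ (Theorem 2.8). Under that hypothesis, this proves the conjecture of [1] near the true parameter.

3. The AT condition is not sufficient. For some priors in the class of [1], every fixed point is strictly AT-stable and every fixed point gives the wrong free energy (Proposition 2.9).

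For the particular parameter values plotted in [1], the conjecture is reduced to explicit scalar inequalities, which we have not evaluated numerically. Our results concern the marginal likelihood and a posterior sample. We do not prove convergence of the error of the posterior mean, or any new mixing bound.

### 1.2 Further related literature

Bounds for regression-type models beyond convexity appear in [8]. For misspecified rank-one matrix estimation, the free energy is given by a Parisi formula [9]. Variational formulas have recently been proved for Ising and spherical perceptrons and for orthogonally invariant Ising models [10, 11], and for non-convex multi-species Ising models [12].

We need such a formula for a general prior. Since the works above concern other spin distributions or interactions, we give a proof in Appendix A. It uses established tools: Guerra's interpolation [13], the Aizenman–Sims–Starr scheme [14], and Panchenko's ultrametricity theorem [15]. The use of Ghirlanda–Guerra identities along an interpolation follows Mourrat [17].

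For mixed $p$-spin models, the replica-symmetric region is characterized by a first-order condition [19], because the Parisi functional is convex [18]. That argument is not available here: the variance of the cavity field depends on the order parameter, and the likelihood contributes a concave term. We use instead a test martingale, as in Mourrat's un-inverted formula [20], together with an identity specific to the quadratic likelihood (Proposition 3.3).

Our criterion is analogous to the description of condensation thresholds through planted models [21]. The mechanism of our counterexample, freezing before the AT instability, was predicted for the binary perceptron in [22]. Replica symmetry breaking in the hard phase of inference problems was predicted in [23].

**Notational conventions.** Constants $C,c>0$ do not depend on $n,d$. The letters $Z,Z'$ denote standard Gaussians. Angle brackets denote Gibbs averages, and superscripts index independent replicas. Limits of random quantities are in probability.

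## 2 Model and main results

### 2.1 Bayesian linear model and the replica-symmetric prediction

The statistician uses a prior $g$ and a noise variance $\sigma^2>0$. Either may be wrong.

**Assumption 2.1.**

(a) $n/d\to\delta\in(0,\infty)$. The variables $x_{ij}\sim\mathcal N(0,1/d)$, $\theta_j^*\sim g_*$ and $\varepsilon_i\sim\mathcal N(0,\sigma_*^2)$ are independent, with $\sigma_*>0$.

(b) $g$ is not a point mass. Either $g$ and $g_*$ have compact support, or both are sub-Gaussian, $g$ has full support, and $\mathbb E\,|\log g([\theta^*-1,\theta^*+1])|<\infty$.

Part (b) covers all pairs of priors allowed in [1]. Define
$$\mathcal Z_d=\int\exp\Big(-\frac{\|\mathbf y-\mathbf X\boldsymbol\theta\|^2}{2\sigma^2}\Big)\,g^{\otimes d}(d\boldsymbol\theta).$$
The marginal likelihood is $(2\pi\sigma^2)^{-n/2}\mathcal Z_d$. Let $\mathcal Z_d(Q,\epsilon)$ be the same integral restricted to the shell
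$$\big|\,d^{-1}\|\boldsymbol\theta-\boldsymbol\theta^*\|^2-Q\,\big|\le\epsilon .$$

For $0\le q\le Q$, set
$$\omega=\frac{\delta}{\sigma^2+Q-q},\qquad \omega_*=\frac{\delta}{\sigma_*^2+q}.$$
The associated scalar channel is
$$\theta^*\sim g_*,\qquad Y=\theta^*+\omega_*^{-1/2}Z,\qquad \mathbb P(d\theta\mid\theta^*,Y)\propto e^{-\omega(Y-\theta)^2/2}g(d\theta).\tag{2.1}$$
Let $\mathrm{mse}=\mathbb E\operatorname{Var}(\theta\mid Y)$ and $\mathrm{mse}_*=\mathbb E(\theta^*-\mathbb E[\theta\mid Y])^2$. We call $(Q,q)$ a *fixed point* if
$$\mathrm{mse}=Q-q,\qquad \mathrm{mse}_*=q.$$
The replica-symmetric potential is
$$f(Q,q)=\mathbb E\log\!\int\! e^{-\omega(Y-\theta)^2/2}g(d\theta)+\frac12\Big[\delta-\delta\log\frac{\delta}{\omega\sigma^2}+(1-\delta)\frac{\omega}{\omega_*}+\frac{\sigma^2\omega^2}{\omega_*}-(\sigma^2+\sigma_*^2)\omega\Big].$$
When $\sigma_*=\sigma$, the fixed points are those of [1], and $f-\frac\delta2\log2\pi\sigma^2$ is the expression in [1, Corollary 2.10]. We set
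$$F_{\rm RS}=\sup_{Q\ge0}\ \min_{0\le q\le Q}f(Q,q).$$
The AT condition at a fixed point is
$$\omega^2\,\mathbb E\big[\operatorname{Var}(\theta\mid Y)^2\big]\le\delta.\tag{AT}$$

### 2.2 A variational formula for the free energy

Fix $Q\ge0$. For a probability measure $\zeta$ on $[0,Q]$, let $m(r)=\zeta([0,r])$ and
$$D(r)=\sigma^2+\int_r^Qm,\qquad b_0=\frac{\sqrt\delta\,\sigma_*}{D(0)},\qquad b(r)=\frac{\sqrt\delta}{D(r)},\qquad p(r)=b_0^2+\int_0^rb^2 .$$
For $\Phi:\mathbb R^k\to\mathbb R$, define
$$\mathcal E_\zeta[\Phi]=\sup_\alpha\ \mathbb E\Big[\Phi\Big(b_0Z+\int_0^Qb\,dW+\int_0^Qmb^2\alpha\,dr\Big)-\frac12\int_0^Qmb^2\|\alpha\|^2dr\Big].\tag{2.2}$$
Here $W$ is a Brownian motion independent of $Z$, and $\alpha$ ranges over square-integrable processes adapted to $(Z,W)$.

When $m$ is a step function, (2.2) is the usual Parisi recursion [18, 24]. Going backward from $Q$, an interval $[r,r')$ on which $m\equiv c$ replaces $\Phi(h)$ by
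$$c^{-1}\log\mathbb E\exp\Big(c\,\Phi\big(h+\sqrt{p(r')-p(r)}\,Z\big)\Big),$$
read as a plain expectation when $c=0$. The result is then averaged over $h=b_0Z$. This identity holds for Lipschitz $\Phi$, and extends to increasing limits of such functions by monotone convergence.

Given $\theta^*$, let $\pi$ be the law of $s=\theta-\theta^*$ under $\theta\sim g$. Put
$$\Phi_\lambda(h)=\log\int\exp\Big(hs+\Big(\lambda-\frac{\delta}{2\sigma^2}\Big)s^2\Big)\pi(ds),\qquad K(\zeta)=\frac{\sigma^2p(Q)}2-\frac{\delta\sigma_*^2}{D(0)}-\frac\delta2\int_0^Q\frac{dr}{D},$$
and
$$\mathcal P(\zeta,\lambda;Q)=\mathbb E_{\theta^*}\mathcal E_\zeta[\Phi_\lambda]-\lambda Q+K(\zeta),\qquad \mathcal P(Q)=\inf_{\zeta,\ \lambda\in\mathbb R}\mathcal P(\zeta,\lambda;Q).$$
The value $+\infty$ is allowed for $\mathcal P(\zeta,\lambda;Q)$, and $-\infty$ for $\mathcal P(Q)$.

**Theorem 2.2.** *Suppose Assumption 2.1 holds, and let $Q\ge0$. For any $c<\mathcal P(Q)$ and any $\epsilon>0$, we have $d^{-1}\log\mathcal Z_d(Q,\epsilon)\ge c$ with probability tending to one. For any $c>\mathcal P(Q)$ and all small $\epsilon>0$, we have $d^{-1}\log\mathcal Z_d(Q,\epsilon)\le c$ with probability tending to one. Moreover, $\mathcal P$ is upper semicontinuous, tends to $-\infty$ at infinity, and*
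$$d^{-1}\log\mathcal Z_d\to F:=\max_{Q\ge0}\mathcal P(Q).$$

Thus $\mathcal P(Q)$ is the free energy of the shell at squared error $Q$. The proof is in Appendix A.

### 2.3 Characterization of replica symmetry

**Definition 2.3.** In the channel (2.1), let $I(t)=I(\theta;\sqrt t\,\theta+Z'\mid Y)$, with $Z'$ independent of everything else. A fixed point satisfies the *information condition* if
$$I(t)\ge\frac\delta2\log\Big(1+\frac t\omega\Big)-\frac{\sigma^2t}{2}\qquad\text{for all }t\ge0.\tag{IC}$$

The right side decreases for $t\ge\delta/\sigma^2-\omega$, so it suffices to check (IC) up to that value.

**Theorem 2.4.** *Suppose Assumption 2.1 holds.*

*(a) $\mathcal P(Q)\le f(Q,q)$ for all $0\le q\le Q$. If $(Q,q)$ is a fixed point, then equality holds if and only if it satisfies (IC).*

*(b) $F\le F_{\rm RS}$. Equality holds if and only if some fixed point with $f(Q,q)=F_{\rm RS}$ satisfies (IC).*

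**Remark 2.5.** By [25], $I'(0)=\mathrm{mse}/2$ and $I''(0)=-\frac12\mathbb E[\operatorname{Var}(\theta\mid Y)^2]$. At a fixed point, the two sides of (IC) therefore have the same value and slope at $t=0$. Comparing their second derivatives gives (AT), so (IC) implies (AT).

Under the LSI assumption of [1], the posterior concentrates on the shell of a fixed point and the free energy equals $f$ there. By part (a), (IC) is a necessary condition for that assumption.

The next result is the decoupling principle of Guo and Verdú [3] for a posterior sample.

**Theorem 2.6.** *Suppose Assumption 2.1 holds and $(Q,q)$ is a fixed point satisfying (IC). Suppose $Q$ is the unique maximizer of $Q'\mapsto\min_{q'}f(Q',q')$. Then $F=f(Q,q)$. For a posterior sample $\boldsymbol\theta$,*
$$W_2\Big(\frac1d\sum_{j=1}^d\delta_{(\theta_j^*,\theta_j)},\ \operatorname{Law}(\theta^*,\theta)\Big)\to0,$$
*where $(\theta^*,\theta)$ is drawn from (2.1).*

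### 2.4 Small and large misspecification

**Example 2.7.** Let $g=g_*$ and $\sigma=\sigma_*$. Write $i(\omega)=I(\theta^*;\sqrt\omega\,\theta^*+Z)$ and
$$\phi(\omega)=i(\omega)+\frac{\sigma^2\omega}{2}-\frac\delta2\log\omega .$$
On the line $q=Q/2$ we have $\omega=\omega_*$ and
$$f(Q,Q/2)=-\phi(\omega)-\frac\delta2\log\frac\delta{\sigma^2}.\tag{2.3}$$
The fixed points on this line are the critical points of $\phi$. Since $I(t)=i(\omega+t)-i(\omega)$, condition (IC) says that $\phi(\omega+t)\ge\phi(\omega)$ for all $t\ge0$. A global minimizer of $\phi$ satisfies it, and we recover the formula of [5, 6].

Approximate message passing reaches the smallest critical point of $\phi$. In the hard phase this is not a global minimizer [26]. It has $\phi''\ge0$, which is (AT), but it violates (IC). Hence the posterior restricted to its shell does not have the replica-symmetric free energy, in agreement with the picture of [23].

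**Theorem 2.8.** *Let $\sigma=\sigma_*$, and suppose $\phi$ has a unique global minimizer $\omega_0$, with $\phi''(\omega_0)>0$ and $g_*$ not a point mass. Let $g_k\to g_*$ weakly, with uniformly bounded sub-Gaussian norms, and let each pair $(g_k,g_*)$ satisfy Assumption 2.1. Then for all large $k$, the prior $g_k$ has a fixed point satisfying the hypotheses of Theorem 2.6. In particular $F=F_{\rm RS}$.*

The hypothesis on $\phi$ is the usual genericity condition, discussed in [26]. The parametric families $g(\cdot,\alpha)$ of [1] are weakly continuous and locally uniformly sub-Gaussian. The theorem therefore applies to all $\alpha$ in a neighborhood of the true parameter.

**Proposition 2.9.** *Let $\delta=1/4$, $\sigma=\sigma_*\le1$, and*
$$g_*=\mathcal N(0,\eta^2),\qquad g=\tfrac12\mathcal N(-1,\eta^2)+\tfrac12\mathcal N(1,\eta^2).$$
*For each $\sigma$ and all small enough $\eta>0$, fixed points exist. Each of them satisfies (AT) strictly and has*
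$$f(Q,q)\ge-1-\tfrac18\log(2/\sigma^2).$$
*On the other hand, $F\le-c/\sigma^2$ for an absolute constant $c>0$.*

For small $\sigma$, every fixed point thus overestimates the free energy, by an amount that diverges as $\sigma\to0$.

Theorems 2.4 and 2.6 are proved in Section 3. Theorem 2.8 and Proposition 2.9 are proved in Section 4.

## 3 Analysis of replica-symmetric fixed points

### 3.1 Preliminaries

Sections 3.1–3.3 use only that $g,g_*$ are sub-Gaussian and that $g$ is not a point mass. The weight $e^{-\omega(Y-\theta)^2/2}$ decreases in $|Y-\theta|$. Chebyshev's association inequality therefore gives
$$\mathbb E\big[|Y-\theta|^k\mid Y\big]\le\int|Y-\theta|^kg(d\theta)\le C_k(1+|Y|^k).\tag{3.1}$$
This bound justifies the differentiations and moment computations below.

**Lemma 3.1.** *Let $p_0=\omega^2/\omega_*$. Then*
$$\mathcal P(\delta_q,0;Q)=f(Q,q),\qquad \partial_\lambda\mathcal P(\delta_q,\lambda;Q)\big|_{\lambda=0}=\mathrm{mse}+\mathrm{mse}_*-Q,$$
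*and*
$$2\,df=(\mathrm{mse}-Q+q)\,dp_0-(\mathrm{mse}+\mathrm{mse}_*-Q)\,d\omega.\tag{3.2}$$
*In particular, the critical points of $f$ are the fixed points.*

*Proof.* For $\zeta=\delta_q$ we have $D(r)=\sigma^2+Q-\max(r,q)$. Hence $p(q)=p_0$, and $p(r)-p(q)=\delta/D(r)-\omega$ for $r\ge q$. The Parisi recursion gives
$$\mathbb E_{\theta^*}\mathcal E_\zeta[\Phi_\lambda]=\mathbb E\log\int\exp\Big(\sqrt{p_0}Zs-\frac{\omega-2\lambda}{2}s^2\Big)\pi(ds).\tag{3.3}$$
Direct integration gives
$$2K=\delta-\delta\log\frac{\delta}{\omega\sigma^2}+\sigma^2p_0-\frac{\delta p_0}{\omega}-(\sigma^2+\sigma_*^2)\omega .$$
Completing the square with $Y=\theta^*+\sqrt{p_0}Z/\omega$ proves the first claim.

At $\lambda=0$, the derivatives of (3.3) in $p_0$ and $\omega$ are $\mathrm{mse}/2$ and $-(\mathrm{mse}+\mathrm{mse}_*)/2$. Those of $K$ are $-(Q-q)/2$ and $Q/2$. This gives the other two formulas. Finally, $(Q,q)\mapsto(p_0,\omega)$ is a diffeomorphism onto its image. ∎

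### 3.2 A lower bound for the Parisi functional

Fix a fixed point $(Q,q)$, and let $m,D,b_0,b,p$ correspond to $\zeta=\delta_q$. Note that $q<Q$, because $\mathrm{mse}>0$.

For $r\ge q$, let
$$U(r,h)=\log\int\exp\Big(hs-\frac{\delta s^2}{2D(r)}\Big)\pi(ds).$$
Define
$$h_q=b_0Z+\int_0^qb\,dW,\qquad dh_r=b^2a_r\,dr+b\,dW_r\quad(r\ge q),$$
where $a_r=\partial_hU(r,h_r)$. The drift is locally Lipschitz, and has linear growth by (3.1).

Let $\rho_r$ be the probability measure proportional to the integrand of $U(r,h_r)$, so that $a_r$ is its mean. Then $\rho_q$ is the posterior law of $s$ in (2.1). By the innovation representation of a Gaussian channel, $\rho_r$ is distributed as the posterior after a further observation with signal-to-noise ratio
$$t(r)=\delta/D(r)-\omega.$$
In particular, $\rho_r$ is a martingale and $da_r=b\operatorname{Var}(\rho_r)\,dW_r$.

For $r<q$, let $a_r$ be the conditional expectation of $a_q$ given $\theta^*,Z,W_{[0,r]}$. Put
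$$A(r)=\mathbb Ea_r^2,\qquad \Delta(r)=A(r)-r,\qquad \Theta(r)=\int_q^rb^2\Delta .$$
The fixed-point equations give $A(q)=q$ and $\mathbb E\int s^2d\rho_r=Q$.

For $r\ge q$, the I-MMSE relation gives $A(r)=Q-2I'(t)$ with $t=t(r)$. Also $Q-r=\delta/(\omega+t)-\sigma^2$ and $dt=b^2dr$. Therefore
$$\Theta(r)=\delta\log(1+t/\omega)-\sigma^2t-2I(t).\tag{3.4}$$
Thus (IC) is equivalent to $\Theta\le0$ on $[q,Q]$.

The definitions of Section 2.2 make sense for any bounded measurable $\tilde m\ge0$, monotone or not. We mark the corresponding quantities with tildes.

**Lemma 3.2.** *For every such $\tilde m$ and every $\tilde\lambda\in\mathbb R$,*
$$\mathcal P(\tilde m,\tilde\lambda;Q)-f(Q,q)\ \ge\ \frac{\sigma^2}{2}\Big[(\tilde b_0-b_0)^2+\int_0^Q(\tilde b-b)^2\Big]+\int_0^Q\kappa\,d\Theta,\tag{3.5}$$
*where $z=D/\tilde D$ and $\kappa=\frac12\tilde mz^2-mz+\frac12m$.*

*Proof.* Use the control $\alpha=a$ in (2.2), and let
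$$H=\tilde b_0Z+\int\tilde b\,dW+\int\tilde m\tilde b^2a\,dr .$$
The Gibbs variational principle, tested with $\rho_Q$, gives
$$\Phi_{\tilde\lambda}(H)\ge a_QH+\Big(\tilde\lambda-\frac{\delta}{2\sigma^2}\Big)\int s^2d\rho_Q-D_{\rm KL}(\rho_Q\|\pi).$$

The martingale integrand of $a$ has expectation $b(r)\chi(r)$. Here $\chi(r)=\mathrm{mse}$ for $r<q$, by Gaussian integration by parts, and $\chi(r)=Q-A(r)$ for $r\ge q$. In both ranges $\chi=D-\sigma^2-m\Delta$. Similarly $\mathbb E[a_QZ]=b_0\,\mathrm{mse}$. Hence
$$\mathbb E[a_QH]=\tilde b_0(\sqrt\delta\sigma_*-\sigma^2b_0)+\int\tilde b\,(\sqrt\delta-\sigma^2b-mb\Delta)+\int\tilde m\tilde b^2A .$$
The cost of the control is $\frac12\int\tilde m\tilde b^2A$. Write $A=r+\Delta$. Since $\tilde m\tilde b^2=(\delta/\tilde D)'$,
$$\int_0^Qr\,\tilde m\tilde b^2\,dr=\frac{\delta Q}{\sigma^2}-\sqrt\delta\int\tilde b .$$
Also
$$\tilde K=\frac{\sigma^2}2\Big(\tilde b_0^2+\int\tilde b^2\Big)-\sqrt\delta\sigma_*\tilde b_0-\frac{\sqrt\delta}2\int\tilde b .$$
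Add these terms, and use $\mathbb E\int s^2d\rho_Q=Q$ to cancel $\tilde\lambda$. This gives
$$\mathcal P(\tilde m,\tilde\lambda;Q)\ge-\mathbb ED_{\rm KL}(\rho_Q\|\pi)+\frac{\sigma^2}{2}\Big[\tilde b_0^2-2b_0\tilde b_0+\int(\tilde b^2-2b\tilde b)\Big]+\int\Delta\Big(\frac{\tilde m\tilde b^2}{2}-mb\tilde b\Big).\tag{3.6}$$

For $(\tilde m,\tilde\lambda)=(m,0)$, both inequalities used above are equalities. Indeed, then $H=h_Q$ and $\rho_Q$ is the Gibbs optimizer. Itô's formula gives $dU=ab\,dW+\frac12b^2a^2dr$ on $[q,Q]$, so the control $a$ attains $\mathbb EU(q,h_q)$, which is (3.3). Subtracting this case from (3.6), and using $\tilde b=zb$, gives (3.5). ∎

### 3.3 Sufficiency and necessity of the information condition

**Proposition 3.3.** *If the fixed point satisfies (IC), then for every probability measure $\tilde\zeta$ on $[0,Q]$ and every $\tilde\lambda$,*
$$\mathcal P(\tilde\zeta,\tilde\lambda;Q)\ge f(Q,q)+\frac{\sigma^2}{2}(\tilde b_0-b_0)^2 .$$

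*Proof.* We first show that $\Theta\le0$ on $[0,q]$ as well. Expand $a_q$ in Hermite polynomials of $h_q$, conditionally on $\theta^*$. For $r\le q$ this gives
$$A(r)=\sum_kc_k\big(p(r)/p(q)\big)^k,\qquad c_k\ge0.$$
Since $p$ is affine on $[0,q]$, the function $A$ is convex there. Its left derivative at $q$ is
$$\frac{\omega^2}\delta\,\mathbb E[\operatorname{Var}(\theta\mid Y)^2],$$
which is at most $1$ by Remark 2.5. As $A(q)=q$, we get $\Delta\ge0$ on $[0,q]$. Hence $\Theta\le0$ on all of $[0,Q]$.

Now integrate the last term of (3.5) by parts. There are no boundary terms. Indeed $\kappa(0^-)=0$, and $\kappa(Q)=0$ because $m(Q)=\tilde m(Q)=z(Q)=1$.

The key identity is
$$z'=\frac{\tilde mz-m}{\tilde D},$$
which follows from $D'=-m$ and $\tilde D'=-\tilde m$. Its numerator equals $\partial\kappa/\partial z$. Consequently, as measures on $[0,Q]$,
$$d\kappa=\Big(\frac12-z\Big)d\zeta+\frac{z^2}{2}\,d\tilde\zeta+\frac{(\tilde mz-m)^2}{\tilde D}\,dr .$$
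The first term is supported at $q$, where $\Theta=0$. The other two are nonnegative. Therefore $\int\kappa\,d\Theta=-\int\Theta\,d\kappa\ge0$. ∎

**Proposition 3.4.** *If the fixed point violates (IC), then $\mathcal P(Q)<f(Q,q)$.*

*Proof.* By (3.4), there is $r_0\in(q,Q]$ with $\Theta(r_0)>0$. For small $\epsilon$ of either sign, let
$$m_\epsilon=m-\epsilon\mathbf 1_{[q,r_0)}.$$
For $\epsilon>0$, this is the distribution function of $(1-\epsilon)\delta_q+\epsilon\delta_{r_0}$.

We claim that $\epsilon\mapsto\mathcal P(m_\epsilon,0;Q)$ is differentiable at $0$. This is clear for $K$. The other term is
$$\frac1{1-\epsilon}\,\mathbb E\log\mathbb E_{Z'}\exp\Big((1-\epsilon)\,U\big(r_0,\sqrt{p_\epsilon(q)}Z+\sqrt{v_\epsilon}Z'\big)\Big),\qquad (1-\epsilon)v_\epsilon=\frac\delta{D(r_0)}-\frac\delta{D_\epsilon(q)}.$$
We have
$$-C(1+h^2+\theta^{*2})\le U(r_0,h)\le \frac{D(r_0)h^2}{2\delta}.$$
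Write the inner expectation as an integral over the second argument $h$ of $U$. For $\epsilon$ near $0$:

- the integrand is at most $Ce^{-ch^2+CZ^2}$;
- the integral is at least $e^{-C(1+Z^2+\theta^{*2})}$;
- the logarithmic $\epsilon$-derivative of the integrand is $O(1+h^2+Z^2+\theta^{*2})$.

The derivative of the logarithm of the integral is therefore $O(1+Z^2+\theta^{*2})$. Dominated convergence proves the claim.

Apply (3.5) with $\tilde m=m_\epsilon$ and $\tilde\lambda=0$. Since $z=1+O(\epsilon)$,
$$\kappa=\tfrac12(m_\epsilon-m)z^2+\tfrac12m(z-1)^2=\tfrac12(m_\epsilon-m)+O(\epsilon^2).$$
Thus, for both signs of $\epsilon$,
$$\mathcal P(m_\epsilon,0;Q)-f(Q,q)\ge-\tfrac\epsilon2\Theta(r_0)+O(\epsilon^2).$$
The left side vanishes at $\epsilon=0$, so its derivative there equals $-\Theta(r_0)/2<0$. Taking $\epsilon>0$ small completes the proof. ∎

### 3.4 Completing the proofs

*Proof of Theorem 2.4.* Part (a) follows from Lemma 3.1 and Propositions 3.3 and 3.4. Together with Theorem 2.2, it gives $F\le F_{\rm RS}$. If a fixed point satisfies (IC) and has $f=F_{\rm RS}$, then $F\ge\mathcal P(Q)=F_{\rm RS}$.

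Conversely, suppose $F=F_{\rm RS}$. Let $Q$ maximize $\mathcal P$, and let $q$ minimize $f(Q,\cdot)$. Then
$$F=\mathcal P(Q)\le f(Q,q)\le F_{\rm RS},$$
so all these quantities are equal. Thus $(\delta_q,0)$ minimizes $\mathcal P(\cdot,\cdot\,;Q)$.

Stationarity in $\lambda$ gives $\mathrm{mse}+\mathrm{mse}_*=Q$. In particular $Q>0$ and $\mathrm{mse}_*<Q$. By (3.2),
$$2\partial_qf=(q-\mathrm{mse}_*)\,\partial_qp_0,\qquad \partial_qp_0>0.$$
This rules out $q=Q$. It forces $q=\mathrm{mse}_*$ both when $q$ is interior and when $q=0$. So $(Q,q)$ is a fixed point, and it satisfies (IC) by part (a). ∎

*Proof of Theorem 2.6.* By Theorem 2.4(a), $\mathcal P(Q)=f(Q,q)=\min_{q'}f(Q,q')$, and $Q$ is the unique maximizer of $\mathcal P$. By Theorem 2.2, the posterior mass outside any shell around $Q$ tends to zero.

Let $\psi$ be continuous with $|\psi|\le1$, and let $\bar\psi=\mathbb E\psi(\theta^*,\theta)$ under (2.1). The upper bound of Section A.2 applies with $\pi$ replaced by $e^{t\psi}\pi$. With $(\zeta,\lambda)=(\delta_q,0)$, it bounds the tilted shell free energy by
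$$f(Q,q)+\mathbb E\log\mathbb E[e^{t\psi}\mid\theta^*,Y]+C\epsilon\ \le\ f(Q,q)+t\bar\psi+t^2/2+C\epsilon .$$
By Chernoff's inequality, the part of the shell where $|d^{-1}\sum_j\psi(\theta_j^*,\theta_j)-\bar\psi|>t$ has posterior mass at most
$$\exp\big(d(-t^2/2+C\epsilon+o(1))\big).$$
Taking $\epsilon$ small gives weak convergence of the empirical law. The empirical second moments of $\theta^*$ and $\theta-\theta^*$ converge to $\mathbb E\theta^{*2}$ and $Q=\mathbb E(\theta-\theta^*)^2$. The convergence therefore holds in $W_2$. ∎

## 4 Analysis of small and large misspecification

*Proof of Theorem 2.8.* Write $f_k$ and $f_*$ for the potentials of the priors $g_k$ and $g_*$. Their derivatives up to order two are expressed through posterior moments, which converge pointwise and are dominated by (3.1). So $f_k\to f_*$ in $C^2$ on compact sets. In the same way, the functions $I(t)$ converge in $C^2$, locally uniformly in $(Q,q,t)$.

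Let $(Q_0,q_0)$, with $q_0=Q_0/2$, be the fixed point of $g_*$ corresponding to $\omega_0$. It satisfies (IC) by Example 2.7. Apply Proposition 3.3 to $\tilde\zeta=\delta_q$, for which $\tilde b_0=\sqrt\delta\sigma/(\sigma^2+Q_0-q)$. This gives
$$f_*(Q_0,q)\ge f_*(Q_0,q_0)+c(q-q_0)^2\qquad(0\le q\le Q_0).\tag{4.1}$$
On the line $q=Q/2$, the scalar noise level is correctly specified. Nonnegativity of relative entropy then gives
$$\min_qf_k(Q,q)\le f_k(Q,Q/2)\le f_*(Q,Q/2).\tag{4.2}$$
By (2.3), the right side tends to $-\infty$ at infinity and has a unique nondegenerate maximum at $Q_0$. By (4.1), $\min_qf_k(Q_0,q)$ converges to that maximum. Hence all maximizers of $\min_qf_k(\cdot,q)$ converge to $Q_0$.

For $Q$ near $Q_0$ and $k$ large, (4.1) shows that $f_k(Q,\cdot)$ has a unique minimizer. This minimizer is near $q_0$ and is nondegenerate. By the implicit function theorem, $\min_qf_k(\cdot,q)$ is $C^2$ near $Q_0$ and converges in $C^2$ to $\min_qf_*(\cdot,q)$.

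The limit lies below $f_*(Q,Q/2)$ and touches it at $Q_0$, so its second derivative there is negative. For large $k$, the maximizer $Q_k$ is therefore unique. With its minimizer $q_k$, it forms a critical point of $f_k$. By Lemma 3.1, $(Q_k,q_k)$ is a fixed point, and it converges to $(Q_0,q_0)$.

At this fixed point, the right side of (3.4) vanishes at $t=0$ together with its derivative. It converges in $C^2([0,\delta/\sigma^2])$ to
$$-2\big(\phi(\omega_0+t)-\phi(\omega_0)\big).$$
This limit is negative for $t>0$ and has a negative second derivative at $0$. Hence (IC) holds for large $k$. ∎

*Proof of Proposition 2.9.* First let $\eta=0$. A fixed point then has $Q=1$ and
$$1-q=\mathbb E\operatorname{sech}^2(\sqrt{p_0}Z)\ge\mathbb Ee^{-p_0Z^2}=(1+2p_0)^{-1/2}.$$
Since $p_0\le\delta(\sigma^2+q)/(1-q)^2$, we obtain
$$q\le1-(1-q)^2\le2\delta(\sigma^2+q).$$
As $\delta=1/4$, this gives $q\le\sigma^2$. Hence $D_0:=\sigma^2+1-q\in[1,2]$, $\omega\le\delta$ and $p_0\le2\delta$. The left side of (AT) is at most $\delta^2<\delta$. Rearranging the potential,
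$$f=\mathbb E\log\cosh(\sqrt{p_0}Z)-\frac12\Big[(1-q)p_0+\frac{\delta(\sigma^2+q)}{D_0}+\delta\log\frac{D_0}{\sigma^2}\Big]\ge-\frac12-\frac18\log\frac2{\sigma^2}.$$

Now let $0<\eta\le1$. Conditioning on the mixture component gives
$$\operatorname{Var}(\theta\mid Y)\le2,\qquad|\mathbb E[\theta\mid Y]|\le1+(\eta^2\delta/\sigma^2)|Y|.$$
For small $\eta$, all fixed points therefore have $(Q-q,q)\in[0,2]\times[0,10]$. The map $(Q-q,q)\mapsto(\mathrm{mse},\mathrm{mse}_*)$ sends this rectangle into itself, so fixed points exist by Brouwer's theorem. As $\eta\to0$, they accumulate at fixed points of the case $\eta=0$. The claims about (AT) and $f$ follow by continuity.

It remains to bound $F$. Integrating out the Gaussian part of the prior gives
$$\mathcal Z_d\le\max_{\boldsymbol\tau\in\{\pm1\}^d}\exp\Big(-\frac{\|\mathbf y-\mathbf X\boldsymbol\tau\|^2}{2(\sigma^2+\eta^2\|\mathbf X\|_{\rm op}^2)}\Big).$$
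For small $\eta$, with probability tending to one, the denominator is at most $4\sigma^2$ and $\|\boldsymbol\theta^*\|^2\le d/4$. Given such a $\boldsymbol\theta^*$, each vector $\mathbf y-\mathbf X\boldsymbol\tau$ has i.i.d. centered Gaussian entries of variance at least $1/4$. Thus
$$\mathbb P(\|\mathbf y-\mathbf X\boldsymbol\tau\|^2\le cd)\le(Cc)^{n/2}.$$
For a small absolute constant $c$, a union bound over the $2^d$ values of $\boldsymbol\tau$ gives $F\le-c/(4\sigma^2)$. ∎

## Appendix A. Proof of Theorem 2.2

Write $\mathbf s=\boldsymbol\theta-\boldsymbol\theta^*$ and $R_{ll'}=\mathbf s^l\cdot\mathbf s^{l'}/d$. Each row of the data defines a centered Gaussian process
$$e_i(\mathbf s)=\mathbf x_i\cdot\mathbf s-\varepsilon_i$$
with covariance $\sigma_*^2+R_{12}$. The Hamiltonian is $\sum_iu(e_i)$, where $u(x)=-x^2/(2\sigma^2)$. Put
$$v_i=u'(e_i),\qquad \Lambda_{ll'}=d^{-1}\sum_iv_i(\mathbf s^l)v_i(\mathbf s^{l'}).$$

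### A.1 Preliminaries

**The control functional.** If $\Phi:\mathbb R^k\to\mathbb R$ is $B$-Lipschitz, then projecting $\alpha$ onto the ball of radius $B$ does not decrease the objective in (2.2). Therefore
$$|\mathcal E_\zeta[\Phi]-\mathcal E_{\tilde\zeta}[\Phi]|\le B\sqrt k\,\big(|b_0-\tilde b_0|+\|b-\tilde b\|_2\big)+\tfrac32B^2\|mb^2-\tilde m\tilde b^2\|_1 .\tag{A.1}$$
This also compares different values of $Q$, with $b$ set to zero beyond $Q$. By conditioning on the noise of the other coordinates, we also have $\mathcal E_\zeta[\sum_j\Phi_j(h_j)]\le\sum_j\mathcal E_\zeta[\Phi_j]$.

**The likelihood term.** Let
$$G(\zeta)=-\frac\delta2\Big(\frac{\sigma_*^2}{D(0)}+\int_0^Q\frac{dr}D\Big).$$
Integration by parts gives $\int mp\,dr=-2G-\sigma^2p(Q)$ and $\int rmb^2\,dr=\delta Q/\sigma^2-\delta\int dr/D$. Hence
$$K=G+\frac{\sigma^2p(Q)}2-\frac{\delta\sigma_*^2}{2D(0)}=G+\frac12\int rp\,d\zeta-\frac{Qp(Q)}2+\frac{\delta Q}{2\sigma^2}.\tag{A.2}$$

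Extend $p$ by constants outside $[0,Q]$, and let $\Gamma(r)=\frac12\int_r^Qp$. The function $\Gamma$ is concave. The functional $G$ is concave in $m$, with derivative $p/2$. These two facts give
$$G(\tilde\zeta)\le G(\zeta)+\int\Gamma\,d(\tilde\zeta-\zeta),\qquad \Gamma(R)+\tfrac12p(r)R\le\Gamma(r)+\tfrac12p(r)r .\tag{A.3}$$

**Cascades.** Let $\zeta$ have atoms $r_0<\dots<r_k$. Its Ruelle cascade is a random probability measure $(w_\tau)$ on $\mathbb N^k$ under which $r_{12}=r_{\tau^1\wedge\tau^2}$ has law $\zeta$. Its overlap array has entries $r_{ll'}$ off the diagonal and $Q$ on the diagonal.

A *field with clock $c$* is a centered Gaussian process $h_\tau$ with covariance $c(r_{\tau\wedge\tau'})$. Each replica adds to it an independent $\mathcal N(0,c(Q)-c(r_k))$ variable.

We use two standard facts [15, Theorems 2.9 and 4.4], [16, Theorem 14.2.1 and Proposition 14.3.2]. In them, $h$ is a vector of i.i.d. fields, and $\Phi$ is Lipschitz or equal to $u$.

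- **(C1)** $\mathbb E\log\langle e^{\Phi(h)}\rangle$ is given by the Parisi recursion with clock $c$. Contributions of independent fields add.
- **(C2)** After tilting by $e^{\Phi(h)}$, the variable $r_{12}$ still has law $\zeta$. Given $r_{12}=r$, the pair $(h^1,h^2)$ is distributed as the endpoints of two optimally controlled processes. These coincide up to time $r$ and are conditionally independent afterwards. For a product of tilts of independent fields, the corresponding pairs are independent given $r_{12}$.

A row $e$ is a field with clock $\sigma_*^2+r$. The recursion for $u$ is solved by $-x^2/(2D(r))-\frac12\int_r^QD^{-1}$. Along the optimal process $X_r$, the variable $-X_r/D(r)$ starts at $-\sigma_*Z/D(0)$ and has differential $-dW/D$. Consequently,
$$\delta\,\mathbb E\log\langle e^{u(e)}\rangle=G(\zeta),\qquad \delta\,\mathbb E[v^1v^2\mid r_{12}]=p(r_{12}),\qquad\delta\,\mathbb E(v^1)^2=p(Q),\tag{A.4}$$
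where the last two expectations are under the tilt by $e^{u(e)}$.

**Perturbed systems.** Fix $B$. A *system* consists of:

- a deterministic finite measure $\mu$ on pairs $(\mathbf s,\tau)$, with $R_{11}\le B^2$ and $\tau$ in a countable set;
- a centered Gaussian process $H_0(\mathbf s,\tau)$ with variance at most $Cd$;
- a Poisson number of independent rows, with mean at most $\delta d$;
- a parameter $\xi=(\xi_k)_{k\ge0}$ with entries in $[1,2]$.

Its Gibbs measure is proportional to $\exp(\sum_iu(e_i)+H_0+H^\xi)\,d\mu$, where
$$H^\xi=d^{3/4}\xi_0R_{11}+d^{3/8}\sum_{k\ge1}2^{-k}\xi_kH_k .$$
The $H_k$ are independent centered Gaussian processes with covariances $(R_{12}/B^2)^k$. The perturbation changes the expected log-partition function by $O(d^{3/4})$.

**Lemma A.1.** *One can assign to each system a number $\mathrm{Err}\in[0,1]$ with the following properties.*

*(a) Its average over uniformly distributed $\xi$ tends to zero, uniformly over systems.*

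*(b) Call a sequence of systems regular if $\mathrm{Err}\to0$. Every regular sequence has a subsequence along which $R_{11}$ converges to a constant $Q_*$, and the law of $R_{12}$ converges to some $\zeta_*$ on $[0,Q_*]$. Along it, the overlap array has the same limit in law as the cascade arrays of any finitely supported $\zeta_k\to\zeta_*$ on $[0,Q_*]$.*

*Proof.* Adding a row changes the log-partition function by an amount between $\langle u(e)\rangle$ and $0$, which has bounded second moment. The Poisson and Gaussian Poincaré inequalities therefore bound its variance by $Cd$.

Since $\sqrt d=o(d^{3/4})$, the convexity argument of [15, Theorem 3.3] applies to each $\xi_k$, including $\xi_0$. On average over $\xi$, and uniformly over systems, it gives
$$\mathbb E\langle|H_k-\mathbb E\langle H_k\rangle|\rangle=o(d^{3/8}),\qquad\mathbb E\langle|R_{11}-\mathbb E\langle R_{11}\rangle|\rangle=o(1).$$
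Multiply $H_k(\mathbf s^1)$ by a bounded function $\Xi$ of the overlaps of $N$ replicas, and integrate by parts as in [15, Theorem 3.2]. The terms containing $R_{11}$ cancel by the second estimate. What remains are the Ghirlanda–Guerra identities
$$\mathbb E\langle\Xi R_{1,N+1}^k\rangle=\frac1N\mathbb E\langle\Xi\rangle\,\mathbb E\langle R_{12}^k\rangle+\frac1N\sum_{l=2}^N\mathbb E\langle\Xi R_{1l}^k\rangle+o(1).$$

Let $\mathrm{Err}$ be a weighted sum of the fluctuation of $R_{11}$ and the defects in these identities for monomials $\Xi$, with each term capped at one. This proves (a).

Any limiting array of a regular sequence satisfies the identities exactly. Such an array is nonnegative and ultrametric, is determined by the law of $R_{12}$, and is a limit of cascade arrays [15, Theorems 2.13, 2.14, 2.16, 2.17]. This proves (b). ∎

We pass from overlap arrays to Gibbs averages as follows. Suppose $\mathbb E\langle V_d^2\rangle\le C$, and the values of $V_d$ at finitely many replicas converge jointly in law. Then, for $M>0$, all moments of $\langle e^{V_d\wedge M}\rangle$ converge. Moreover,
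$$-\langle|V_d|\rangle\le\log\langle e^{V_d\wedge M}\rangle\le M.$$
So $\mathbb E\log\langle e^{V_d\wedge M}\rangle$ converges to a limit determined by the limiting laws.

If also $\mathbb E\langle e^{2V_d}\rangle\le C$, the truncation can be removed uniformly. When $V_d\le0$, the same moment argument applies to averages of bounded continuous functions under the tilt by $e^{V_d}$.

**Lemma A.2.** *Along the subsequence in Lemma A.1(b), a fresh row satisfies*
$$\delta\,\mathbb E\log\langle e^{u(e)}\rangle\to G(\zeta_*).$$
*If the mean number of rows is $\delta d$, and $p$ corresponds to $(Q_*,\zeta_*)$, then $\Lambda_{11}-p(Q_*)$ and $\Lambda_{12}-p(R_{12})$ tend to zero in $L^2$.*

*Proof.* Given the replicas, a fresh row is Gaussian with covariance $\sigma_*^2+R_{ll'}$. The first claim follows from the preceding paragraph and (A.4).

For continuous $\psi$, Mecke's formula for Poisson processes gives
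$$\mathbb E\langle\Lambda_{12}\psi(R_{12})\rangle=\delta\,\mathbb E\frac{\langle v^1v^2\psi(R_{12})e^{u(e^1)+u(e^2)}\rangle}{\langle e^{u(e)}\rangle^2},$$
where $e$ is a fresh row. Likewise, up to $O(1/d)$, $\mathbb E\langle\Lambda_{12}^2\rangle$ is $\delta^2$ times the tilted average of $v^1v^2v'^1v'^2$ for two fresh rows $e,e'$.

These tilts decrease in $e^2$, respectively in $e^2+e'^2$. By Chebyshev's association inequality they do not increase the moments of those quantities. We may therefore truncate the factors $v$ and pass to cascades.

By (C2) and (A.4), the two limits are $\int p\psi\,d\zeta_*$ and $\int p^2d\zeta_*$. Taking $\psi=p$ shows that $\mathbb E\langle(\Lambda_{12}-p(R_{12}))^2\rangle\to0$. The same computation with one replica shows that the first two moments of $\Lambda_{11}$ converge to $p(Q_*)$ and $p(Q_*)^2$. ∎

### A.2 The upper bound

Fix $Q$, a measure $\zeta$ on $[0,Q]$, and $\epsilon\in(0,1)$. We claim that, uniformly over nonzero finite measures $\mu$ on $\{|R_{11}-Q|\le\epsilon\}$,
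$$\frac1d\mathbb E\log\int e^{\sum_{i\le n}u(e_i)}d\mu\le\frac1d\mathcal E_\zeta\Big[\log\int e^{\mathbf h\cdot\mathbf s}d\mu\Big]+K(\zeta)-\frac{\delta Q}{2\sigma^2}+C\epsilon+o(1).\tag{A.5}$$

By (A.1), we may assume that $\zeta$ has finitely many atoms, the largest being $r_k$. Let $\mathbf h_\tau\in\mathbb R^d$ have i.i.d. Gaussian coordinates with covariance $p(r_{\tau\wedge\tau'})$. With $N_t$ Poisson of mean $t\delta d$, and averaging also over $\xi$, define
$$\varphi(t)=\frac1d\mathbb E\log\sum_\tau w_\tau\int\exp\Big(\sum_{i\le N_t}u(e_i)+\sqrt{1-t}\,\mathbf h_\tau\cdot\mathbf s-\frac{1-t}2p(r_k)\|\mathbf s\|^2+H^\xi\Big)d\mu .$$
Differentiating the Poisson weights and integrating by parts in $\mathbf h$ gives
$$\varphi'(t)=\delta\,\mathbb E\log\langle e^{u(e)}\rangle+\tfrac12\mathbb E\langle p(r_{12})R_{12}\rangle .$$

Conditionally on $(w_\tau)$, this is a system with $B^2=Q+1$. Along a convergent regular sequence of such systems, the first term tends to $G(\zeta_*)$, with $|Q_*-Q|\le\epsilon$. Replacing $Q_*$ by $Q$, and $\zeta_*$ by its image under $r\mapsto r\wedge Q$, changes $G$ by at most $C\epsilon$. The first inequality in (A.3) then gives
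$$\delta\,\mathbb E\log\langle e^{u(e)}\rangle\le G(\zeta)+\mathbb E\langle\Gamma(R_{12})\rangle-\int\Gamma d\zeta+C\epsilon+o(1).$$
All terms are bounded, and every regular sequence has a convergent subsequence. By Lemma A.1(a), the inequality thus holds after averaging over $\xi$, uniformly in $\mu$, $t$ and $(w_\tau)$.

Now average over $(w_\tau)$. By (C2), $r_{12}$ has law $\zeta$. The second inequality in (A.3) yields
$$\varphi'(t)\le G(\zeta)+\tfrac12\int rp\,d\zeta+C\epsilon+o(1).$$

Each row changes the expected log-partition function by a bounded amount. So $\varphi(1)$ equals the left side of (A.5) up to $o(1)$. By (C1),
$$\varphi(0)=\frac1d\mathcal E_\zeta\Big[\log\int e^{\mathbf h\cdot\mathbf s}d\mu\Big]-\frac{Qp(Q)}2+O(\epsilon)+o(1).$$
Integrating in $t$ and using (A.2) proves (A.5).

Condition on $\boldsymbol\theta^*$, and let $\mu$ be the restriction of $\prod_j\pi_j$ to the shell. If $\mu=0$ there is nothing to prove. Otherwise, for every $\lambda$,
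$$\log\int e^{\mathbf h\cdot\mathbf s}d\mu\le\sum_j\Phi_\lambda(h_j;\theta_j^*)-d\Big(\lambda-\frac\delta{2\sigma^2}\Big)Q+C_\lambda\epsilon d .$$
The conditional variance of $\log\mathcal Z_d(Q,\epsilon)$ is at most $Cd$, by the Efron–Stein inequality over rows. Also $\mathcal E_\zeta[\Phi_\lambda]\ge-C_\lambda(1+\theta^{*2})$ by Jensen's inequality. Whenever $\mathcal P(\zeta,\lambda;Q)$ is finite, the law of large numbers now gives, in probability,
$$d^{-1}\log\mathcal Z_d(Q,\epsilon)\le\mathcal P(\zeta,\lambda;Q)+C_\lambda\epsilon+o(1).$$
This proves the upper bound in Theorem 2.2.

### A.3 The lower bound for bounded coordinates

Suppose each $\pi_j$ is a probability measure on $[-B,B]$ that depends only on $\theta_j^*$. Fix $Q_0$ with $\mathcal P(Q_0)>-\infty$, and fix $L\ge1$. Consider the system with $H_0=0$, a mean of $\delta d$ rows, and
$$\mu=e^{-Ld(R_{11}-Q_0)^2/2}\prod_j\pi_j .$$
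Let $A_d$ be its log-partition function averaged over all randomness, including $\boldsymbol\theta^*$ and $\xi$. We show that
$$\liminf_{d\to\infty}\,(A_{d+1}-A_d)\ge\mathcal P(Q_0)-CL^{-1/3},\tag{A.6}$$
with $C$ independent of $L$.

*Adding one coordinate.* Call the new coordinate $s_0$. Realize the rows in dimension $d+1$ as
$$\sqrt{\frac d{d+1}}\,e_i+\frac{\gamma_is_0+\gamma_i'\sigma_*}{\sqrt{d+1}},$$
with independent standard Gaussians $\gamma_i,\gamma_i'$, together with a Poisson$(\delta)$ number of new rows.

The perturbations in dimensions $d+1$ and $d$ have covariances and deterministic parts that differ by $O(d^{-1/4})$. By Gaussian interpolation, we may replace the first by the second at cost $o(1)$. Expanding the squares gives
$$A_{d+1}-A_d=\mathbb E\log\langle e^V\rangle+o(1),$$
where the bracket also integrates $s_0$ against $\pi_{d+1}$, and
$$\begin{aligned}V={}&\frac d{d+1}\Big(\frac{\sigma^2}2\Lambda_{11}+s_0h+\sigma_*h'\Big)-\frac{\sum_i(\gamma_is_0+\gamma_i'\sigma_*)^2}{2\sigma^2(d+1)}+\sum_{\rm new}u(e_i)\\&+\frac L2(R_{11}-Q_0)^2-L(R_{11}-Q_0)(s_0^2-Q_0).\end{aligned}$$
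Here $h=d^{-1/2}\sum_i\gamma_iv_i$ and $h'=d^{-1/2}\sum_i\gamma_i'v_i$. Given the old system, these are independent Gaussian processes with covariance $\Lambda_{12}$.

Condition on $\xi$ and $\theta_1^*,\dots,\theta_d^*$. The moment bounds in the proof of Lemma A.2 give $\mathbb E\langle V^2\rangle\le C_L$ uniformly. By Jensen's inequality, the conditional increment is uniformly bounded below. By Lemma A.1(a), it then suffices to bound that increment along convergent regular sequences.

*Passing to the limit.* Along such a sequence, put $\lambda=-L(Q_*-Q_0)$. By Lemma A.2, the values of $V$ at finitely many replicas have the same limit in law as those of
$$s_0h+\Big(\lambda-\frac\delta{2\sigma^2}\Big)s_0^2+\sigma_*h'+\sum_{\rm new}u(e_i)+\frac{\sigma^2p(Q_*)}2-\frac{\delta\sigma_*^2}{2\sigma^2}-\lambda Q_0+\frac L2(Q_*-Q_0)^2$$
on cascades approximating $\zeta_*$, where $h$ and $h'$ have clock $p$.

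For a lower bound, replace $V$ by $V\wedge M$ and pass to the cascades. Then let $M\to\infty$, which is allowed because the cascade expression has bounded exponential moments. By (C1), the three groups of independent fields contribute as follows:

- the terms in $s_0$ contribute $\mathbb E_{\theta^*}\mathcal E_{\zeta_*}[\Phi_\lambda]$;
- the new rows contribute $G(\zeta_*)$;
- the field $h'$ contributes $\frac{\sigma_*^2}2\int m\,dp=\frac{\delta\sigma_*^2}2\big(\sigma^{-2}-D(0)^{-1}\big)$.

By (A.2), the limiting increment is therefore at least
$$\mathbb E_{\theta^*}\mathcal E_{\zeta_*}[\Phi_\lambda]-\lambda Q_0+K(\zeta_*)+\frac L2(Q_*-Q_0)^2 .$$

Now replace $Q_*$ by $Q_0$, and $\zeta_*$ by its image under $r\mapsto r\wedge Q_0$. The function $\Phi_\lambda$ is $B$-Lipschitz for every $\lambda$. By (A.1), the replacement costs at most $C|Q_*-Q_0|^{1/2}$, uniformly in $\lambda$. Since
$$\inf_{x\ge0}\big(Lx^2/2-C\sqrt x\big)\ge-C'L^{-1/3},$$
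we obtain (A.6).

*Concentration.* Summing the increments bounds $\liminf A_d/d$ from below. Removing the perturbation and using exactly $n$ rows changes $A_d$ by $o(d)$.

The resulting log-partition function has conditional variance $O(d)$ given $\boldsymbol\theta^*$. Its conditional mean has bounded differences in each $\theta_j^*$. To see this, compare with the model in which $s_j=0$. Jensen's inequality over the $j$th column of $\mathbf X$ bounds the expected difference below by $-C_L$. It also bounds it above by
$$C_L+\tfrac12B^2\,\mathbb E\sup_{\mathbf s}\Lambda_{11},$$
which is bounded because $\mathbb E\|\mathbf X\|_{\rm op}^2\le C$. The total variance is therefore $O(d)$.

The region $|R_{11}-Q_0|>\epsilon$ contributes at most $e^{-L\epsilon^2d/2}$ to the penalized partition function. Taking $L$ large proves the lower bound in Theorem 2.2 for bounded coordinates.

### A.4 Completing the proof

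For compactly supported priors, Section A.3 applies directly.

In the other case of Assumption 2.1(b), restrict $\pi$ to $[-B,B]$ with $B\ge1$, and call the resulting functional $\mathcal P_B$. The logarithm of the retained mass is integrable. After normalizing, Section A.3 and the law of large numbers give the lower bound $\mathcal P_B(Q)$. We must show that $\mathcal P_B(Q)\uparrow\mathcal P(Q)$.

For $Q=0$, letting $\lambda\to-\infty$ shows that both sides equal $\mathbb E\log\pi(\{0\})+K$.

Let $Q>0$. Because $g$ has full support, there are uniformly bounded intervals $J^\pm(\theta^*)$ with $\mathbb E|\log\pi(J^\pm)|<\infty$ and
$$\mathbb E\sup_{J^-}s^2<Q<\mathbb E\inf_{J^+}s^2 .$$
When $|\theta^*|$ is below a large constant, take a short interval near $0$ for $J^-$, and an interval far from $0$ for $J^+$. Otherwise take $[-1,1]$ for both.

Using $\alpha=0$ in (2.2) and restricting to these intervals gives
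$$\mathcal P_B(\zeta,\lambda;Q)\ge c|\lambda|-C,$$
uniformly in $\zeta$ and in large $B$. By (A.1), the functions $\mathcal P_B(\cdot,\cdot\,;Q)$ are continuous. By monotone convergence, they increase to $\mathcal P(\cdot,\cdot\,;Q)$. Their sublevel sets are thus compact and nested, so their infima converge to $\mathcal P(Q)$.

The two shell bounds are now proved. They imply that $\mathcal P$ is upper semicontinuous, since a shell around $Q$ contains smaller shells around all nearby points.

Finally, sub-Gaussianity of $g$ bounds the prior mass of $\{R_{11}\ge Q\}$ by $e^{d(C-cQ)}$, with probability tending to one. Hence $\mathcal P(Q)\to-\infty$, and large values of $Q$ do not contribute to $\mathcal Z_d$. Covering the remaining compact interval by finitely many shells gives $d^{-1}\log\mathcal Z_d\to\max_Q\mathcal P(Q)$. ∎
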